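\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lem}{Lemma}
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{corollary}[lem]{Corollary}
\newtheorem{definition}[lem]{Definition}
\newtheorem*{remark}{Remark}

\title{Exact dimensionality for random dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Eckmann--Ruelle conjecture for stationary measures: an ergodic stationary measure of a random $C^{1+\alpha}$ dynamical system with no zero Lyapunov exponent is exact dimensional. Apart from logarithmic moments, the law of the maps is arbitrary, and we assume no conformality, contraction or mixing. The result covers Furstenberg measures of non-discrete laws on flag varieties and ergodic measures of nonlinear, non-conformal iterated function systems.
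\end{abstract}
\maketitle

\section{Introduction}

The dimension of invariant measures of smooth maps (e.g.\ \cite{Yo,LY,BPS}) and that of stationary measures of random maps (e.g.\ \cite{FH,HS,Fe,LL}) have both been studied at length. In the deterministic case the basic question, raised by Eckmann and Ruelle \cite{ER}, is settled. Barreira, Pesin and Schmeling \cite{BPS} proved that the pointwise dimension of an ergodic hyperbolic measure exists almost everywhere. In the random case this has been established only for particular classes of systems. The aim of this paper is to prove it in general.

Let $T_0,T_1,\dots$ be independent, identically distributed smooth maps of a compact manifold $M$, and consider the Markov chain $X_{n+1}=T_nX_n$. A probability measure $\mu$ is stationary if $\mu=\E\,(T_0)_*\mu$. It is \emph{exact dimensional} if there is a constant $d$ such that
\[
\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=d\qquad\text{for $\mu$-almost every }x.
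\]
The Hausdorff, packing and information dimensions of $\mu$ then all equal $d$. The problem is whether every ergodic stationary measure without zero Lyapunov exponents is exact dimensional.

Two laws of $X_0$ should be distinguished. The \emph{quenched} law, or sample measure, is obtained by fixing all the maps, past and future. Its exact dimensionality for random diffeomorphisms is due to Liu and Xie \cite{LX}. The \emph{annealed} law is $\mu$ itself. It is an average of uncountably many overlapping sample measures, and their theorem does not determine its local behaviour. For contracting systems, for instance, the sample measures are atomic.

For the annealed law, Feng and Hu \cite{FH} treated conformal iterated function systems. Affine ones were treated by B\'ar\'any and K\"aenm\"aki \cite{BK} and in full generality by Feng \cite{Fe}, and a family of planar nonlinear ones by Jurga and Lee \cite{JL}. For random matrix products the result is due to Hochman and Solomyak \cite{HS} in $SL_2(\R)$, to Rapaport \cite{Ra} for finitely supported laws on projective spaces, and to Ledrappier and Lessa \cite{LL} for discrete laws on flag varieties. He, Jiao and Xu \cite{HJX} treated finitely supported laws on diffeomorphisms of the circle. A recent preprint \cite{Co}, which we cite from memory, allows arbitrary laws when there is a single, negative, exponent. The theory of endomorphisms of Qian and Xie \cite{QX} and Shu \cite{Sh} is also close, since finitely many random maps can be driven by a smooth expanding map. A general law has infinite entropy and admits no such model. We know of no earlier result for general laws with several exponents, whether of the same sign or not.

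Our setting comes from the work of Marie and Rousseau \cite{MR} on random recurrence. They regard the random orbit as an observation, in the sense of \cite{RS}, of a deterministic skew product that preserves a product measure. In this way they identify the quenched and annealed recurrence rates with the lower and upper pointwise dimensions of $\mu$. They do not ask whether these two dimensions agree. We take up that question. The product form means that conditioning on the whole future noise leaves the law of $X_0$ unchanged. From there we pass from the annealed law to the quenched one step by step, revealing the past noise together with a coarse description of the orbit. Kac's lemma gives this description finite entropy, as in Ma\~n\'e's argument \cite{Ma}. We then measure what each step tells us about a small cube around $X_0$, using the sandwich method of Algoet and Cover \cite{AC}. The division of time according to the exponents is that of Ledrappier and Young \cite{LY}, but we need neither invariant foliations nor holonomy estimates.

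Section~\ref{sec:def} contains the definitions. In Section~\ref{sec:res} we state the main results (Theorems~\ref{th:cond} and~\ref{th:stat}) and deduce that the recurrence rates of \cite{MR} coincide. Section~\ref{sec:mat} deals with random matrix products and Section~\ref{sec:nonlin} with nonlinear examples. The main proof is in the last section.

\section{Random dynamical systems and pointwise dimension}\label{sec:def}

Throughout, $M$ is a closed Riemannian manifold and $0<\alpha\le1$. Logarithms, entropies and Lyapunov exponents are taken in base $2$. Let $(\Omega,P)$ be a standard probability space and $\vartheta$ a $P$-preserving Borel map, not necessarily invertible. Let $T_\omega:M\to M$ be maps such that $(\omega,x)\mapsto T_\omega x$ is Borel. The associated skew product is
\[
S(\omega,x)=(\vartheta\omega,T_\omega x),
\]
and we write $T^n_\omega=T_{\vartheta^{n-1}\omega}\circ\dots\circ T_\omega$. We use the notion of stationarity of \cite{MR}.

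\begin{definition}
A probability measure $\mu$ on $M$ is \emph{stationary} if $P\otimes\mu$ is $S$-invariant. It is \emph{ergodic} if $P\otimes\mu$ is ergodic.
\end{definition}

When $P$ is a Bernoulli measure on one-sided sequences of maps, these are the usual notions for the Markov chain \cite{Ki}. Our smoothness assumption is that each $T_\omega$ is $C^{1+\alpha}$ and
\begin{equation}\label{eq:mom}
\int\log^+\|T_\omega\|_{C^{1+\alpha}}\,dP<\infty,\qquad
\iint\log^+\|(D_xT_\omega)^{-1}\|\,dP\,d\mu<\infty .
\end{equation}
The maps need not be invertible. An ergodic stationary measure is \emph{hyperbolic} if none of the Lyapunov exponents of $D_xT^n_\omega$ is zero.

The proof only involves the orbit as a stationary process. It costs nothing to let the maps depend also on a second, finitely valued, source of noise.

\begin{definition}\label{def:orbit}
A \emph{stationary random orbit} consists of an invertible ergodic transformation $\Theta$ of a standard probability space $(\cX,\P)$, Borel functions $X,\omega,\xi$ on $\cX$ with values in $M$, in $\Omega$ and in a finite set, and a jointly Borel family of maps $f_{\omega,\xi}:M\to M$, such that
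\[
\omega_{n+1}=\vartheta\omega_n,\qquad X_{n+1}=f_{\omega_n,\xi_n}(X_n)\qquad(n\in\Z).
\]
Here and below $U_n=U\circ\Theta^n$ for a function $U$ on $\cX$.

The orbit is \emph{regular} if there are a function $B\ge2$ with $\E\log B<\infty$ and invertible linear maps $\cD:T_{X_0}M\to T_{X_1}M$, depending measurably on the point of $\cX$, with the following property. The map $F=\exp_{X_1}^{-1}\circ f_{\omega_0,\xi_0}\circ\exp_{X_0}$ is defined for $|v|\le1/B$, and there
\begin{equation}\label{eq:reg}
|F(v)-\cD v|\le B|v|^{1+\alpha},\qquad \|\cD\|\le B,\qquad\|\cD^{-1}\|\le B .
\end{equation}
The orbit is \emph{hyperbolic} if the cocycle $\cD$ has no zero exponent.
\end{definition}

Increasing $B$ if necessary, we assume that $1/B$ is less than the injectivity radius. The lower and upper pointwise dimensions $\underline d_\mu(x)$ and $\overline d_\mu(x)$ are the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0$.

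\section{Quenched dimension, annealed dimension and recurrence rate}\label{sec:res}

\subsection{Conditional laws}
Let $\mu_{\omega}$ be the conditional law of $X_0$ given $\omega_0=\omega$. The following theorem is proved in Section~\ref{sec:proofs}.

\begin{theorem}\label{th:cond}
For every regular hyperbolic stationary random orbit there is a constant $d$ such that, almost surely,
\[
\underline d_{\mu_{\omega_0}}(X_0)=\overline d_{\mu_{\omega_0}}(X_0)=d .
\]
\end{theorem}

If $\vartheta$ is invertible, then $\omega_0$ determines the noise at all times, and we recover the quenched theorem of \cite{LX}. If $\vartheta$ is not invertible, the past noise is averaged out in $\mu_\omega$. This is the case that interests us.

\subsection{Stationary measures}

\begin{theorem}\label{th:stat}
Every ergodic hyperbolic stationary measure of a random dynamical system satisfying \eqref{eq:mom} is exact dimensional.
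\end{theorem}

\begin{proof}
Let $(\cX,\P,\Theta)$ be the natural extension of $(\Omega\times M,P\otimes\mu,S)$. Let $(\omega,X)$ be the projection to $\Omega\times M$, and take $\xi$ constant. By Taylor's formula, \eqref{eq:reg} holds with $\cD=D_XT_\omega$ and
\[
B=C\big(2+\|T_\omega\|_{C^{1+\alpha}}+\|\cD^{-1}\|\big)^C ,
\]
where $C$ depends only on $M$. By \eqref{eq:mom} the orbit is regular. The law of $(\omega_0,X_0)$ is a product, so $\mu_\omega=\mu$, and Theorem~\ref{th:cond} applies.
\end{proof}

\begin{remark}
Hyperbolicity cannot be dropped, even for a single diffeomorphism \cite{KS}. Some control of the inverse derivative is also needed, because every probability measure is the stationary measure of a system of independent random constant maps.
\end{remark}

Consider now the quenched and annealed return times
\[
\tau^\omega_{r,p}(x)=\inf\{k>p:\dist(T^k_\omega x,x)<r\},\qquad
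\mathbf T_{r,p}(x)=\int\tau^\omega_{r,p}(x)\,dP(\omega).
\]
The lower and upper recurrence rates are obtained by dividing the logarithm of either quantity by $-\log r$, taking the lower or upper limit as $r\to0$, and letting $p\to\infty$. Correlations decay \emph{super-polynomially} if for all Lipschitz $g,h$
\[
\Big|\iint g(T^n_\omega x)h(x)\,dP\,d\mu-\int g\,d\mu\int h\,d\mu\Big|\le\theta_n\|g\|_{\rm Lip}\|h\|_{\rm Lip},
\]
where $\theta_n$ decays faster than every power of $n$.

\begin{corollary}
Under the assumptions of Theorem~\ref{th:stat}, suppose that correlations decay super-polynomially. Then the four recurrence rates, lower and upper, quenched and annealed, equal $\dim_H\mu$ almost everywhere.
\end{corollary}

\begin{proof}
By \cite[Section 3]{MR}, the lower rates are at most $\underline d_\mu$ and the upper rates at most $\overline d_\mu$ almost everywhere. Under super-polynomial decay there is equality almost everywhere on $\{\underline d_\mu>0\}$. By Theorem~\ref{th:stat}, $\underline d_\mu=\overline d_\mu=\dim_H\mu$. Use the equalities if this number is positive and the inequalities if it is zero.
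\end{proof}

\section{Random matrix products}\label{sec:mat}

Let $\nu$ be a probability measure on $SL_n(\R)$ with $\int\log\|g\|\,d\nu<\infty$. We do not assume that $\nu$ is discrete.

\begin{corollary}\label{co:mat}
\begin{enumerate}[(i)]
\item If the Lyapunov spectrum of $\nu$ is simple, then every ergodic $\nu$-stationary measure on every full or partial flag variety of $\R^n$ is exact dimensional.
\item If the semigroup generated by the support of $\nu$ is strongly irreducible and proximal, then the stationary measure on the projective space is exact dimensional.
\end{enumerate}
\end{corollary}

The hypothesis of (i) holds whenever that semigroup is Zariski dense \cite{GM}. The corollary removes the discreteness assumptions from the exact dimensionality theorems of \cite{LL} and \cite{Ra}.

\begin{proof}
The $C^2$ norms of the actions of $g$ and $g^{-1}$ on a flag variety are bounded by a constant times a power of $\|g\|$. So \eqref{eq:mom} holds, and we only have to check hyperbolicity.

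On the natural extension let $\R^n=\bigoplus E_i$ be the Oseledets splitting of the matrix cocycle, with exponents $\lambda_1>\lambda_2>\cdots$. Each subspace $V$ of the flag $X_0$ is equivariant. Oseledets' theorem for the restriction to $V$ gives $V=\bigoplus(V\cap E_i)$. In case (i) the $E_i$ are lines, so the tangent space at $X_0$ is a sum of spaces $\operatorname{Hom}(E_i,E_j)$ with $i\ne j$. The derivative acts on such a space with exponent $\lambda_j-\lambda_i\neq0$.

In case (ii) the stationary measure is unique, $E_1$ is a line, and every non-zero vector almost surely grows with exponent $\lambda_1$ \cite[Chapter III]{BL}. Hence $X_0=E_1$, and the exponents are the numbers $\lambda_j-\lambda_1<0$ with $j>1$.
\end{proof}

\section{Nonlinear examples}\label{sec:nonlin}

\subsection{Iterated function systems}
Let $f_1,\dots,f_N$ be $C^{1+\alpha}$ maps defined near a compact set $K\subset\R^n$. Assume that they map $K$ into itself as strict contractions, and that their derivatives on $K$ are invertible with norm less than $1$. Let $\Pi(i_1i_2\dots)=\lim_k f_{i_1}\circ\dots\circ f_{i_k}(x)$, $x\in K$, be the coding map. We impose no separation, domination or conformality condition.

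\begin{corollary}
For every ergodic shift-invariant measure $m$, the measure $\Pi_*m$ is exact dimensional.
\end{corollary}

\begin{proof}
Place a neighbourhood of $K$ in a large torus and extend the $f_i$ as Borel maps. Let $(\xi_k)_{k\in\Z}$ be the ergodic stationary process for which $(\xi_{-1},\xi_{-2},\dots)$ has law $m$. Put $X_k=\Pi(\xi_{k-1}\xi_{k-2}\dots)$, and let $\Omega$ be a point. Then $X_{k+1}=f_{\xi_k}(X_k)$, condition \eqref{eq:reg} holds with $B$ constant, and all exponents are negative. Apply Theorem~\ref{th:cond}.
\end{proof}

\subsection{Small random perturbations of Anosov diffeomorphisms}
The diffeomorphisms in a small $C^1$ neighbourhood of an Anosov diffeomorphism share stable and unstable cone fields with uniform expansion. So every ergodic stationary measure of a law supported in this neighbourhood is hyperbolic. If $\log^+\|T\|_{C^{1+\alpha}}$ is integrable, Theorem~\ref{th:stat} shows that all these measures are exact dimensional, however singular the law of the perturbation.

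\section{Proofs}\label{sec:proofs}

We fix a regular hyperbolic stationary random orbit. Points of $\cX$ are denoted by $\zeta$, and invariant null sets are discarded without comment. For a countably valued random variable $V$, we write $\P(V\mid\cG)$ for the conditional probability of the value that $V$ actually takes. We use two elementary facts repeatedly.
\begin{enumerate}
\item[(a)] If $U_t\ge0$ and $\E U_t\le1$ for $t=1,2,\dots$, then almost surely $U_t\le t^2$ for large $t$. This follows from Markov's inequality and the Borel--Cantelli lemma.
\item[(b)] Let $U$ take values in a standard Borel space. For almost every $\zeta$, if $V$ is constant on $\{U=U(\zeta)\}$, then $\P(V\mid U)=1$ at $\zeta$. Indeed, the conditional measures are carried by the level sets of $U$.
\end{enumerate}

Embed $M$ in some $\R^D$. For $z\in[0,1)^D$ and an integer $u\ge0$, let $Q_u(x)$ be the intersection of $M$ with the half-open cube of the grid $z+2^{-u}\Z^D$ that contains $x$. These \emph{cells} are nested. There are at most $C2^{Du}$ cells of level $u$, each of diameter at most $C2^{-u}$. Put $\beta_u(x)=\dist(x,M\setminus Q_u(x))$. For fixed $x$, the set of $z$ with $\beta_u(x)<\eta2^{-u}$ has measure at most $C\eta$. By Fubini's theorem we can fix $z$ so that $\beta_u(X)>0$ almost surely for all $u$, and
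\[
\sum_{u\ge1}\P\big(\beta_u(X)<u^{-2}2^{-u}\big)<\infty .
\]
By stationarity and the Borel--Cantelli lemma, for each $s>0$ we have almost surely
\begin{equation}\label{eq:bd}
\beta_u(X_{-j}),\ \beta_u(X_0),\ \beta_u(X_j)\ \ge\ u^{-2}2^{-u}\qquad\text{for $u=\lceil sj\rceil$ and all large $j$.}
\end{equation}
For integer $t$ put
\[
Y_t=Q_t(X_0),\qquad \iota_t=-\log\P(Y_t\mid\omega_0)=-\log\mu_{\omega_0}(Q_t(X_0)).
\]
By \eqref{eq:bd}, the lower and upper limits of $\iota_t/t$ are the lower and upper pointwise dimensions of $\mu_{\omega_0}$ at $X_0$. Almost surely they are at most $D$, as for any measure on $\R^D$.

Fix $0<\eps<1$ such that the exponents differ from each other and from $0$ by more than $10\eps$. The first lemma contains all the geometry we need.

\begin{lem}\label{lem:geo}
There are a countably valued function $A$ on $\cX$ with entropy $H(A)<\infty$, and a function $R\ge1$ with $\log R_n=o(|n|)$ almost surely, with the following property. Suppose that $\zeta$ and $\zeta'$ have the same $\omega_a$ and the same $A_m$ for $a\le m<b$. Put $\Delta_m=\dist(X_m(\zeta),X_m(\zeta'))$, and evaluate $B$ and $R$ at $\zeta$. Then
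\begin{equation}\label{eq:lip}
B_m^{-2}\Delta_m\le\Delta_{m+1}\le B_m^2\Delta_m\qquad(a\le m<b).
\end{equation}
Moreover, let $\lambda_-<\lambda_+$ be consecutive terms of the list formed by $-\infty$, the exponents and $+\infty$. Then for $a\le n\le b$
\begin{equation}\label{eq:dich}
\Delta_n\le R_n\max\Big\{R_a\,2^{(\lambda_-+2\eps)(n-a)}\Delta_a,\ R_b\,2^{-(\lambda_+-2\eps)(b-n)}\Delta_b\Big\},
\end{equation}
where a term with an infinite $\lambda_\pm$ is omitted.
\end{lem}

\begin{proof}
Let $T_{X_0}M=\bigoplus E_i$ be the Oseledets splitting of $\cD$ \cite{Ar}. Let $\lambda_i$ be the exponents, $\lambda_*=\max|\lambda_i|$, and let $\cD^{(n)}$ denote the $n$-step cocycle. For $v\in E_i$ put
\[
\|v\|=\sum_{n\in\Z}2^{-\lambda_in-\eps|n|}\,|\cD^{(n)}v| .
\]
For general $v$ let $\|v\|$ be the largest norm of its components. Then
\[
2^{\lambda_i-\eps}\|v\|\le\|\cD v\|\le2^{\lambda_i+\eps}\|v\|\qquad(v\in E_i).
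\]
Choose $\ell$ so that the set $\Gamma$ on which $\ell^{-1}|v|\le\|v\|\le\ell|v|$ for all $v$ has positive measure.

The visits of an orbit to $\Gamma$ cut $\Z$ into \emph{excursions} $[m,m+\tau)$, where $m$ and $m+\tau$ are consecutive visits. Let $W$ be the product of the $B_j$ over the excursion containing $0$. Since $B\ge2$, we have $2^\tau\le W$. Kac's lemma, in its form for sums along excursions, gives
\[
\int_\Gamma\log W\,d\P=\E\log B<\infty .
\]
By the ergodic theorem for the induced map, $\log W_n=o(|n|)$. Put $R=\ell\,W^{\lambda_*+4}$, and define $\rho$ by
\[
\rho^\alpha=(1-2^{-\eps})\,\ell^{-2}W^{-7-\lambda_*}\ \text{ on }\Gamma,\qquad \rho^\alpha=B^{-3}\ \text{ off }\Gamma .
\]
Then $\rho^\alpha\le B^{-3}$ everywhere and $\E|\log\rho|<\infty$. Let $u$ be the first level at which all cells have diameter at most $\rho$, and put
\[
A=(\xi,u,Q_u(X)).
\]
Since $\E u<\infty$ and there are at most $C2^{Du}$ cells of level $u$, we have $H(A)<\infty$.

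Let $\zeta,\zeta'$ be as in the statement. For $a\le m<b$ the two orbits use the same map, and $\Delta_m\le\rho_m$. Write $X_m(\zeta')=\exp_{X_m(\zeta)}v_m$, so that $v_{m+1}=F_m(v_m)$ and $|v_m|=\Delta_m$. The nonlinear term in \eqref{eq:reg} is at most $|v_m|/(2B_m)$, which gives \eqref{eq:lip}.

Now let $m<m+\tau$ be consecutive visits of $\zeta$ to $\Gamma$ in $[a,b]$. Summing the nonlinear terms and using \eqref{eq:lip}, we get
\[
|v_{m+\tau}-\cD_m^{(\tau)}v_m|\le\tau W_m\,(W_m^2|v_m|)^{1+\alpha}\le W_m^6|v_m|^{1+\alpha}.
\]
By the choice of $\rho$ on $\Gamma$,
\[
\|v_{m+\tau}-\cD_m^{(\tau)}v_m\|\le(1-2^{-\eps})\,2^{-(\lambda_*+1)\tau}\|v_m\| .
\]
Split $v=v^-+v^+$ according to the exponents $\le\lambda_-$ and $\ge\lambda_+$. Say that $v$ is \emph{dominated} if $\|v^+\|\ge\|v^-\|$. The last estimate gives
\begin{align*}
\|v^-_{m+\tau}\|&\le2^{(\lambda_-+2\eps)\tau}\|v_m\|&&\text{always},\\
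\|v^+_{m+\tau}\|&\ge2^{(\lambda_+-2\eps)\tau}\|v_m\|&&\text{if $v_m$ is dominated}.
\end{align*}
In particular, domination passes from each visit to the next.

Let $a'\le n'\le b'$ be visits in $[a,b]$. If $v_{n'}$ is dominated, then
\[
\|v_{n'}\|\le2^{-(\lambda_+-2\eps)(b'-n')}\|v_{b'}\| .
\]
If it is not, then neither is $v_m$ at any earlier visit in $[a,b]$, and
\[
\|v_{n'}\|\le2^{(\lambda_-+2\eps)(n'-a')}\|v_{a'}\| .
\]
For non-zero vectors, only the first case occurs when $\lambda_-=-\infty$, and only the second when $\lambda_+=+\infty$.

Take for $a'$ and $b'$ the first and last visits in $[a,b]$, and for $n'$ an endpoint in $[a,b]$ of the excursion containing $n$. Replacing $m\in\{a,n,b\}$ by $m'$ changes the time by at most $\log W_m$. By \eqref{eq:lip}, it changes the distance by a factor at most $W_m^2$. This proves \eqref{eq:dich}. If $[a,b]$ contains no visit, it lies in a single excursion, and \eqref{eq:dich} follows directly from \eqref{eq:lip}.
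\end{proof}

We shall reveal first the labels $A_0,A_1,\dots$, and then the pairs $(\omega_{-1},A_{-1})$, $(\omega_{-2},A_{-2}),\dots$ The two directions of time are treated together, with the following notation.
\[
\begin{array}{c|c|c}
&\text{forward}&\text{backward}\\ \hline
\varphi&\Theta&\Theta^{-1}\\
L&A_0&(\omega_{-1},A_{-1})\\
\cB&\text{trivial $\sigma$-algebra}&\sigma(\omega_0)\\
\cH^m&\sigma(\omega_{-m},A_{-m},\dots,A_{-1})&\sigma(\omega_0,A_0,\dots,A_{m-1})
\end{array}
\]
The $\cH^m$ increase to a $\sigma$-algebra $\cH^\infty$. Put
\[
\cK=\cH^\infty\vee\sigma(X\circ\varphi^{-j}:j\ge0).
\]
For a $\sigma$-algebra $\cG$, let $\cG_{[k]}$ be generated by the functions $U\circ\varphi^k$ with $U$ $\cG$-measurable.

Let $\pi$ be the conditional law of $L$ given $\cB$. For $\cB\subset\cG\subset\cK$ let $I(\cG)=I(L;\cG\mid\cB)$ be the conditional mutual information. We use its standard properties \cite{Gr}. It increases with $\cG$ and is continuous along increasing sequences of $\sigma$-algebras. When it is finite, the conditional law of $L$ given $\cG$ has a density with respect to $\pi$. If $p_\cG$ denotes the value of this density at $L$, then $\log p_\cG$ is integrable with mean $I(\cG)$.

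The noise may have infinite entropy. The next lemma shows that the orbit carries only finitely much information about each step of it.

\begin{lem}\label{lem:fin}
In both directions, $I(\cK)<\infty$.
\end{lem}

\begin{proof}
In the forward direction $I(\cK)\le H(A)$. In the backward direction $I(\cK)\le H(A)+I(\omega_{-1};\cK\mid\omega_0)$. So it is enough to bound $I(\omega_{-1};Z\mid\omega_0)$ independently of $m$, where
\[
Z=(A_j,Q_m(X_j))_{0\le j<m}.
\]
Let $t=\lceil(2\,\E\log B+2)n\rceil$ and $V=(A_{-n},\dots,A_{-1},Y_t)$. The $\sigma$-algebras $\sigma(\omega_{-k})$ increase with $k$, so
\begin{equation}\label{eq:tel}
\sum_{k=0}^{n-1}I(\omega_{-k-1};V\mid\omega_{-k})=H(V\mid\omega_0)-H(V\mid\omega_{-n})\le H(V)\le C_1n,
\end{equation}
with $C_1$ independent of $n$ and $m$.

With probability tending to $1$ we have $\prod_{j=1}^nB_{-j}^2\le2^{t-n}$. Let $m\le k<n$. On this event, by \eqref{eq:lip}, any point with the same $(\omega_{-k},V)$ satisfies $\Delta_j\le C2^{-n}$ for $-k\le j\le0$. Since $\beta_m(X)>0$, fact (b) shows that $(\omega_{-k},V)$ determines the cells in $Z_{-k}$ with probability tending to $1$, uniformly in $k$. The labels in $Z_{-k}$ are part of $V$. By Fano's inequality, $H(Z_{-k}\mid\omega_{-k},V)\to0$ uniformly in $k$. Hence
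\begin{align*}
I(\omega_{-k-1};V\mid\omega_{-k})&\ge I(\omega_{-k-1};Z_{-k}\mid\omega_{-k})-H(Z_{-k}\mid\omega_{-k},V)\\
&=I(\omega_{-1};Z\mid\omega_0)-o(1).
\end{align*}
Insert this in \eqref{eq:tel} and let $n\to\infty$ to get $I(\omega_{-1};Z\mid\omega_0)\le C_1$.
\end{proof}

Let $\chi_1<\dots<\chi_q$ be the positive exponents in the forward direction, and the absolute values of the negative exponents in the backward direction. Put
\[
\chi_{q+1}=\infty,\qquad s_i=\chi_{i+1}-4\eps\quad(0\le i\le q),\qquad N=\lceil t/s_0\rceil,
\]
with the convention $1/\infty=0$. Thus $N=0$ if $q=0$. We write $N^+$ and $N^-$ for the forward and backward values of $N$. For each $t$, the information available before step $k$ is
\[
\cG_k=\begin{cases}\sigma(\omega_0,A_0,\dots,A_{k-1})&\text{forward},\\
\sigma(\omega_{-k},A_{-k},\dots,A_{N^+-1})&\text{backward}.\end{cases}
\]
The backward sequence starts where the forward one is at step $N^+$. In both directions
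\[
\cG_{k+1}=\cG_k\vee\sigma(L\circ\varphi^k),\qquad \cH^m_{[k]}\subset\cG_k\subset\cH^\infty_{[k]}\quad(m\le k).
\]

Let $V_t$ be either $Y_t$ or a constant, so that $\cG_k\vee\sigma(V_t)\subset\cK_{[k]}$. By Lemma~\ref{lem:fin}, the conditional law of $L\circ\varphi^k$ given $\cG_k\vee\sigma(V_t)$ has a density with respect to $\pi\circ\varphi^k$. Let $p_k^V$ be its value at $L\circ\varphi^k$, and put
\[
J^V_t(a,b)=\sum_{at\le k<bt}\log p^V_k\qquad(0\le a<b<\infty).
\]
We write $J^Y$ and $J^0$ in the two cases. Bayes' formula gives
\begin{equation}\label{eq:bayes}
J^Y_t(a,b)-J^0_t(a,b)=\log\frac{\P(Y_t\mid\cG_{\lceil bt\rceil})}{\P(Y_t\mid\cG_{\lceil at\rceil})}.
\end{equation}
The reciprocal of the ratio has expectation at most $1$. So by (a), almost surely,
\begin{equation}\label{eq:pos}
J^Y_t(a,b)-J^0_t(a,b)\ge-2\log t\qquad\text{for large }t.
\end{equation}

\begin{lem}\label{lem:sand}
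\begin{enumerate}[(i)]
\item Let $\cC\subset\cK$ be a $\sigma$-algebra such that $\cC_{[k]}$ increases with $k$. Suppose that, for large $t$, $V_t$ is $\cC_{[k]}$-measurable for all $k\ge at$. Then almost surely
\[
\limsup_{t\to\infty}J^V_t(a,b)/t\le(b-a)\,I(\cH^\infty\vee\cC).
\]
\item There is a function $\Psi$, with $\Psi(\gamma)\to0$ as $\gamma\to0$, for which the following holds. Let $Z$ be finitely valued and $\cK$-measurable, let $m\ge0$ and $0<\gamma<1$, and let $G$ be an event with $\P(G)\ge1-\gamma$. Suppose that for almost every $\zeta$ and all large $t$,
\[
\P\big(Z\circ\varphi^k\mid\cG_k\vee\sigma(V_t)\big)=1
\]
whenever $k\ge m$, $at\le k<bt$ and $\varphi^k\zeta\in G$. Then almost surely
\[
\liminf_{t\to\infty}J^V_t(a,b)/t\ge(b-a)\big(I(\cH^m\vee\sigma(Z))-\Psi(\gamma)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $\cG=\cH^\infty\vee\cC$. The $\cG_{[k]}$ form a filtration, $L\circ\varphi^k$ is $\cG_{[k+1]}$-measurable, and $\cG_{[k]}\supset\cG_k\vee\sigma(V_t)$ for $k\ge at$. Hence $p^V_k/(p_\cG\circ\varphi^k)$ is $\cG_{[k+1]}$-measurable. Its conditional expectation given $\cG_{[k]}$ is at most $1$, because the denominator is the true conditional density and the numerator is a $\cG_{[k]}$-measurable density. The product of these ratios over $at\le k<bt$ therefore has expectation at most $1$. By (a), for large $t$,
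\[
J^V_t(a,b)\le2\log t+\sum_{at\le k<bt}\log p_\cG\circ\varphi^k .
\]
The ergodic theorem concludes.

(ii) For $\cB\subset\cG\subset\cK$ we have $\E(p_\cG/p_\cK)\le1$ and
\[
\log^+p_\cG\le\log^+p_\cK+\log^+(p_\cG/p_\cK).
\]
By Lemma~\ref{lem:fin}, the family of all $\log^+p_\cG$ is thus uniformly integrable. Put
\[
\Psi(\gamma)=\sup\big\{\E(1_E\log^+p_\cG):\cB\subset\cG\subset\cK,\ \P(E)\le\gamma\big\}-\log(1-\gamma)-\gamma\log\gamma .
\]
Then $\Psi(\gamma)\to0$ as $\gamma\to0$.

Now take $\cG=\cH^m\vee\sigma(Z)$. For each value $y$ of $Z$, let $p^y(\cdot)$ be the $\cH^m$-measurable density of $L$ given $\cH^m$ and $Z=y$. We set $p^y\equiv1$ where $\P(Z=y\mid\cH^m)=0$. Let $\widehat Z_k$ be the first, in a fixed order, of the most likely values of $Z\circ\varphi^k$ given $\cG_k\vee\sigma(V_t)$. For $k\ge m$ consider
\[
(1-\gamma)\,\big(p^y\circ\varphi^k\big)\big|_{y=\widehat Z_k}+\gamma ,
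\]
and for $k<m$ the constant $1$. This is a $\cG_k\vee\sigma(V_t)$-measurable probability density with respect to $\pi\circ\varphi^k$. Let $g_k$ be its value at $L\circ\varphi^k$.

We argue as in (i), with the filtration $\cG_k\vee\sigma(V_t)$. The product of the $g_k/p_k^V$ has expectation at most $1$, so $J_t^V(a,b)\ge\sum_k\log g_k-2\log t$ for large $t$. By the hypothesis, for large $t$ and $k\ge m$ in the range of the sum, $\log g_k\ge h\circ\varphi^k$, where
\[
h=1_G\big(\log p_\cG+\log(1-\gamma)\big)+1_{G^c}\log\gamma .
\]
Since $\E h\ge I(\cG)-\Psi(\gamma)$, the ergodic theorem again concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cond}]
Apply Lemma~\ref{lem:sand} with $V_t$, $\cC$ and $Z$ trivial, and let $m\to\infty$ and $\gamma\to0$. This gives, almost surely,
\begin{equation}\label{eq:J0}
J^0_t(a,b)/t\longrightarrow(b-a)\,I(\cH^\infty).
\end{equation}

\smallskip\noindent\emph{Step 1: the revealed data determine $Y_t$.}
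Let $\zeta'$ have the same $\omega_{-N^-}$ and the same $A_{-N^-},\dots,A_{N^+-1}$ as $\zeta$. Apply \eqref{eq:dich} on $[-N^-,N^+]$ with $n=0$ and with $\lambda_-<0<\lambda_+$. In each direction with $q\geq1$ we have
\[
(\chi_1-2\eps)N\ge\frac{\chi_1-2\eps}{\chi_1-4\eps}\,t ,
\]
and in a direction with $q=0$ the corresponding term of \eqref{eq:dich} is omitted. Since $\log R_n=o(|n|)$, there is $c>0$ such that $\Delta_0\le2^{-(1+c)t}$ for $t\ge t_0(\zeta)$. By \eqref{eq:bd}, $Y_t(\zeta')=Y_t(\zeta)$ for large $t$. By (b), the conditional probability of $Y_t$ given these data is then $1$. So \eqref{eq:bayes} gives, for large $t$,
\begin{equation}\label{eq:dec}
\iota_t=\sum_{\pm}\sum_{i=1}^q\big(J^Y_t-J^0_t\big)(1/s_i,1/s_{i-1}),
\end{equation}
where $\sum_\pm$ is the sum over the two directions.

\smallskip\noindent\emph{Step 2: upper bound.}
Fix a direction. For $1\le i<q$ and $m_0\ge1$ put
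\[
\cC^{m_0}=\sigma\big(Q_{\lceil s_ij\rceil}(X\circ\varphi^{-j}):j\ge m_0\big),\qquad
\kappa_i=\inf_{m_0}I(\cH^\infty\vee\cC^{m_0}).
\]
Since the cells are nested, $\cC^{m_0}_{[k]}$ increases with $k$. Taking $j=k$ shows that $Y_t$ is $\cC^{m_0}_{[k]}$-measurable when $k\ge\max(m_0,t/s_i)$.

For $i=q$ put $\cC=\sigma(X\circ\varphi^{-j}:j\ge0)$ and $\kappa_q=I(\cK)$. Then $\cC_{[k]}$ increases with $k$, and $Y_t$ is $\cC_{[k]}$-measurable for all $k\ge0$.

For every $i$ the number $\delta_i=\kappa_i-I(\cH^\infty)$ is finite and non-negative. Lemma~\ref{lem:sand}(i) and \eqref{eq:J0} give
\begin{equation}\label{eq:up}
\limsup_{t\to\infty}\frac1t\big(J^Y_t-J^0_t\big)(1/s_i,1/s_{i-1})\le\Big(\frac1{s_{i-1}}-\frac1{s_i}\Big)\delta_i .
\end{equation}

\smallskip\noindent\emph{Step 3: lower bound.}
Put $b_i=1/(\chi_i+4\eps)$, so that $1/s_i<b_i<1/s_{i-1}$. Let $0\le j\le m\le k<b_it$. Suppose that $\zeta'$ agrees with $\zeta$ on $Y_t$ and on the variables generating $\cG_k$. Then $\Delta_0\le C2^{-t}$.

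Apply \eqref{eq:dich} on $[0,k]$ with $(\lambda_-,\lambda_+)=(\chi_i,\chi_{i+1})$ in the forward direction. In the backward direction apply it on $[-k,0]$ with $(\lambda_-,\lambda_+)=(-\chi_{i+1},-\chi_i)$. In both cases, the distance between the values of $X\circ\varphi^{k-j}$ at $\zeta$ and at $\zeta'$ is at most
\[
C\,(R\circ\varphi^{k-j})\max\Big\{R\,2^{(\chi_i+2\eps)(k-j)-t},\ (R\circ\varphi^k)\,2^{-(\chi_{i+1}-2\eps)j}\Big\}.
\]
Here $(\chi_i+2\eps)k-t\le-2\eps b_it$, and $\max_{0\le l\le b_it}R\circ\varphi^l=2^{o(t)}$. So for $t\ge t_0(\zeta)$ this distance is at most
\begin{equation}\label{eq:pred}
\max\Big\{2^{-\eps b_it},\ C\,(R\circ\varphi^{k-j})(R\circ\varphi^k)\,2^{-(\chi_{i+1}-2\eps)j}\Big\}.
\end{equation}
The second term is absent when $i=q$.

Fix $\gamma\in(0,1)$, and suppose first that $i<q$. Recall that $s_i=\chi_{i+1}-4\eps$. By \eqref{eq:bd} and $\log R_n=o(|n|)$, we can choose $m_0$ so that, with probability at least $1-\gamma/2$,
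\begin{equation}\label{eq:good}
\beta_{\lceil s_ij\rceil}(X\circ\varphi^{-j})>C\,(R\circ\varphi^{-j})\,R\,2^{-(\chi_{i+1}-2\eps)j}\qquad\text{for all }j\ge m_0 .
\end{equation}
For $m\ge m_0$ put
\[
Z=\big(Q_{\lceil s_ij\rceil}(X\circ\varphi^{-j})\big)_{m_0\le j\le m}.
\]
Let $G$ be the event that \eqref{eq:good} holds and that its left side exceeds $\eta$ for $m_0\le j\le m$. We take $\eta>0$ so small that $\P(G)\ge1-\gamma$.

If $t$ is large and $\varphi^k\zeta\in G$, then \eqref{eq:pred} shows that $Z\circ\varphi^k$ takes the same value at $\zeta'$ as at $\zeta$. By (b), the hypothesis of Lemma~\ref{lem:sand}(ii) holds for $(a,b)=(1/s_i,b_i)$. As $m\to\infty$,
\[
I(\cH^m\vee\sigma(Z))\longrightarrow I(\cH^\infty\vee\cC^{m_0})\ge\kappa_i ,
\]
while the error $\Psi(\gamma)$ does not depend on $m$.

If $i=q$, take $Z=(Q_m(X\circ\varphi^{-j}))_{0\le j\le m}$, and let $G$ be the event that $\beta_m(X\circ\varphi^{-j})>\eta$ for $0\le j\le m$, with $\eta$ small. The same argument applies, and $I(\cH^m\vee\sigma(Z))\to\kappa_q$.

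In both cases we let $m\to\infty$ and then $\gamma\to0$. With \eqref{eq:J0}, and with \eqref{eq:pos} on the remaining range $(b_i,1/s_{i-1})$, we obtain
\begin{equation}\label{eq:low}
\liminf_{t\to\infty}\frac1t\big(J^Y_t-J^0_t\big)(1/s_i,1/s_{i-1})\ge\Big(b_i-\frac1{s_i}\Big)\delta_i .
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
As $\eps\to0$, the coefficients of $\delta_i$ in \eqref{eq:up} and \eqref{eq:low} tend to the same positive number $1/\chi_i-1/\chi_{i+1}$. For small $\eps$ their ratio is at most $1+C_2\eps$, where $C_2$ depends only on the exponents. Define the constant
\[
d_\eps=\sum_\pm\sum_{i=1}^q\Big(b_i-\frac1{s_i}\Big)\delta_i .
\]
By \eqref{eq:dec}, \eqref{eq:up} and \eqref{eq:low}, almost surely
\[
d_\eps\le\liminf_{t\to\infty}\frac{\iota_t}t\le\limsup_{t\to\infty}\frac{\iota_t}t\le(1+C_2\eps)\,d_\eps .
\]
In particular $d_\eps\le D$. The sequence $\iota_t$ does not depend on $\eps$. Letting $\eps\to0$ along a sequence, we conclude that $\iota_t/t$ converges almost surely to a constant.
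\end{proof}

\begin{remark}
The proof gives
\[
d=\lim_{\eps\to0}\sum_\pm\sum_{i=1}^q\delta_i\Big(\frac1{\chi_i}-\frac1{\chi_{i+1}}\Big),
\]
which has the shape of the Ledrappier--Young formula. We have not identified the $\delta_i$, which depend on $\eps$, with entropies along invariant foliations. So our results do not contain the explicit formulas that \cite{Fe,Ra,LL} obtain in their settings.
\end{remark}

\end{document}
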